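\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{dependencies}[claim]{Dependencies}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\pe{\prec_{\mathrm e}}
\newcommand\cL{\mathcal L}
\newcommand\m{\mathfrak m}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\renewcommand\restriction{\mathbin\upharpoonright}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\val}{Val}
\DeclareMathOperator{\Cor}{Cor}

\title[The transfer problem for inaccessibles]{A microscopic approach to the transfer problem for inaccessible cardinals}
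\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the transfer problem for $\kappa$-like models at inaccessible cardinals in the constructible universe. If $V=L$, $\lambda$ is $n$-Mahlo, and $\kappa$ is an inaccessible that is not $(n+1)$-Mahlo, then every countable theory with a $\lambda$-like model has a $\kappa$-like model. The proof comes with a completeness theorem. As a consequence, in $L$, the logic with the quantifier ``there exist $\kappa$ many'' is recursively axiomatizable for every uncountable cardinal $\kappa$.

The models are unions of chains of end extensions. These chains are carried through limit stages by the microscopic approach of Brodsky and Rinot to the construction of Souslin trees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1957, Mostowski \cite{Mos57} added cardinality quantifiers to first-order logic and raised the problem of axiomatizing the resulting logics. Given an infinite cardinal $\kappa$, read $Qx\,\varphi$ as ``at least $\kappa$ many $x$ satisfy $\varphi$''. A model under this reading is a \emph{$\kappa$-model}. Let $\val_\kappa$ be the set of sentences, in a fixed recursive vocabulary, that hold in all $\kappa$-models. For which uncountable $\kappa$ is $\val_\kappa$ recursively enumerable?

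Fuhrken \cite{Fuh64} tied this problem to a question about orderings. A linear order is \emph{$\kappa$-like} iff it has size $\kappa$ and each of its points has fewer than $\kappa$ predecessors. Write $\lambda\to\kappa$ iff every countable first-order theory that has a model with a $\lambda$-like distinguished ordering also has one with a $\kappa$-like ordering. The \emph{transfer problem} is to determine when this relation holds. The classical answers, surveyed in \cite{Sch85}, are as follows.

\begin{fact}\label{classical}
Let $\kappa$ and $\lambda$ be uncountable cardinals.
\begin{enumerate}
\item \textup{(Fuhrken, Vaught, Chang, Jensen \cite{Fuh64,Vau64,Cha65,Jen72})} Assume $V=L$. If $\lambda$ is regular and $\kappa$ is a successor, then $\lambda\to\kappa$, and $\val_\kappa$ is recursively enumerable.
\item \textup{(Keisler \cite{Kei68})} If $\lambda$ is a strong limit and $\kappa$ is singular, then $\lambda\to\kappa$. If $\kappa$ is a singular strong limit, then $\val_\kappa$ is recursively enumerable.
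\item \textup{(Schmerl and Shelah \cite{SS72})} If $\lambda$ is $n$-Mahlo for all $n<\omega$, then $\lambda\to\kappa$, and $\val_\lambda$ is recursively enumerable.
\item \textup{(Schmerl \cite{Sch72})} If $\kappa$ is $n$-Mahlo and $\lambda$ is an inaccessible that is not $n$-Mahlo, then $\lambda\not\to\kappa$.
\end{enumerate}
\end{fact}

This leaves the inaccessibles of finite Mahlo rank. The problem of $\kappa$-like models at $n$-Mahlo cardinals appears on Shelah's list \cite[\S1]{She00}. To our knowledge, it was open even in $L$ whether the first two inaccessibles transfer to one another, and whether $\val_\kappa$ is recursively enumerable for the first inaccessible $\kappa$.

The classical methods meet two different obstacles here.

$\br$ The arguments of Chang and Jensen keep an initial segment of the model fixed by making it suitably saturated. In an inaccessible-like model, each initial segment must stay fixed long after the construction has outgrown any saturation that it might have.

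$\br$ The argument of Schmerl and Shelah produces indiscernibles that control all initial segments at once, but it needs every finite degree of Mahloness.

We shall instead view an end extension as a branch through a tree of types. Such a tree may have no branches at a stage of uncountable cofinality. The same danger arises in the construction of higher Souslin trees, and Brodsky and Rinot \cite{BR17,BR21} handle it uniformly by their \emph{microscopic approach}. One builds a canonical branch along each ladder of a coherent system, by a rule that does not know where the ladder ends. Every limit that will be needed later has then already been provided. We adapt this scheme to chains of models.

\subsection{The main results}

\begin{thma}
Assume $V=L$ and let $n<\omega$. If $\lambda$ is $n$-Mahlo and $\kappa$ is an inaccessible that is not $(n+1)$-Mahlo, then $\lambda\to\kappa$.

For $n=0$, the assumption $V=L$ may be replaced by the nonexistence of $0^\sharp$.
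\end{thma}

Together with Clauses (3) and (4) of Fact~\ref{classical}, this determines the transfer relation between inaccessibles in $L$: $\lambda\to\kappa$ holds iff, for every $n<\omega$, if $\kappa$ is $n$-Mahlo then so is $\lambda$.

\begin{thmb}
Assume $V=L$. Then $\val_\kappa$ is recursively enumerable for every uncountable cardinal $\kappa$.
\end{thmb}

The axioms for the new cases are given in Corollary~\ref{completeness}. We also obtain new $\kappa$-like models of set theory, a subject studied by Keisler and Morley \cite{KM68} and by Enayat \cite{Ena01}; see Corollary~\ref{zfcmodels}.

\subsection{Conventions}
Inaccessible means strongly inaccessible. A cardinal is \emph{$0$-Mahlo} iff it is inaccessible. It is \emph{$(n+1)$-Mahlo} iff it is inaccessible and the $n$-Mahlo cardinals are stationary in it. The letter $\kappa$ will always denote a regular uncountable cardinal, except in the proof of Theorem~B.

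\subsection{Notation}
For a set of ordinals $C$, $\acc(C)$ is the set of its nonzero elements $\beta$ with $\sup(C\cap\beta)=\beta$. The increasing enumeration of $C$ is $\langle C(\epsilon)\mid\epsilon<\otp(C)\rangle$.

\section{How to build a long chain of end extensions}

\subsection{Good models}
Let $\cL$ be a finite relational language containing $\in$ and $\lhd$. The theory $\zfc_0(\cL)$ is $\zfc$, with its schemes extended to all $\cL$-formulas, plus the statement that $\lhd$ is a linear order of the universe in which every nonempty set has a least element. The theory $\zfc_{n+1}(\cL)$ adds the scheme asserting that every closed unbounded class of ordinals, definable with parameters, contains an $n$-Mahlo cardinal. If $\delta$ is $n$-Mahlo and $\lhd$ well-orders $V_\delta$, then every expansion of $(V_\delta,{\in},{\lhd})$ to $\cL$ satisfies $\zfc_n(\cL)$.

Until Section~\ref{transfer}, a \emph{model} is a model of $\zfc_0(\cL)$ for some such $\cL$. Models have definable Skolem functions, and a \emph{term} is a function definable with parameters. For an ordinal $c$ of a model $M$, let $M\restriction c$ be the substructure consisting of the members of $(V_c)^M$. We use the following terminology.
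\begin{itemize}
\item $M\pe M'$ means that $M'$ is an elementary extension of $M$ in which no set of $M$ gains new members. Then $M\restriction c=M'\restriction c$ for all ordinals $c$ of $M$.
\item $a\equiv_c a'$ means that $a$ and $a'$ satisfy the same formulas with parameters in $M\restriction c$.
\item The \emph{cofinality} of $M$ is that of its ordinals.
\item $M$ is \emph{$\kappa$-like} iff $|M|=\kappa$ and $|M\restriction c|<\kappa$ for all $c$.
\end{itemize}

Enumerate the $\cL$-formulas recursively, and let $\Cor_j(x)$ say that $x$ is a nonzero limit ordinal and that the first $j$ formulas are absolute for $V_x$. By reflection, $\Cor_j$ holds on a definable closed unbounded class.

\begin{defn}
An ordinal $c$ of $M$ is \emph{correct} iff $M\restriction c\prec M$, equivalently, iff it satisfies $\Cor_j$ for every $j<\omega$. A set $a\in M$ is \emph{correct} iff $M\models\forall x\in a\,\Cor_j(x)$ for every $j<\omega$. A model is \emph{good} iff it is recursively saturated.
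\end{defn}

Correctness is expressed by a set of formulas, so it is absolute between $M$ and $M'$ when $M\pe M'$. The union of an elementary chain of good models is good. The next lemma is standard (cf.~\cite{Schl78}).

\begin{lemma}\label{good}
Let $M$ be a model.
\begin{enumerate}
\item If $M$ is $\omega$-nonstandard, then every structure in a finite language that is an element of $M$ is recursively saturated.
\item $M$ is good iff it is $\omega$-nonstandard and its correct ordinals are cofinal.
\item If $M$ is good, then for all ordinals $\xi,d$ of $M$, there is in $M$ a correct set of order-type $\xi$ lying above $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clause (1) follows by overspill, using the satisfaction relation that $M$ has for the structure. Clause (3) and the forward implication of (2) assert that certain recursive types are realized, and these types are finitely satisfiable by reflection. For the backward implication of (2), the parameters of a recursive type lie in $M\restriction c$ for some correct $c$, and (1) applies to $M\restriction c$.
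\end{proof}

The following lemma plays the role that normality plays for trees.

\begin{lemma}[Moving Lemma]\label{moving}
Suppose that $M$ is good, $a\in M$, and $f$ is a function definable without parameters. Suppose that $\delta:=f(a)$ is a correct ordinal and that $c<\delta$. Then for every ordinal $d$ of $M$, there is $a'\equiv_c a$ with $f(a')>d$.
\end{lemma}
\begin{proof}
The requirements on $a'$ form a recursive type with parameters $a,c,d$, so it suffices to deal with finitely many formulas $\varphi_i(x,\bar u)$. The sets
$$s_i:=\{\bar u\in V_c\mid\varphi_i(a,\bar u)\}$$
belong to $M\restriction\delta$. Consider the class of all ordinals $f(x)$, for $x$ giving rise to the same sets $s_i$. It is definable from parameters in $M\restriction\delta$. If it were bounded, it would therefore have a bound below $\delta$. But it contains $\delta$.
\end{proof}

\subsection{End types}
\begin{defn}
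A complete type $p(\bar x)$ over $M$, in any number of variables, is an \emph{end type} iff for every term $t$ and every $v\in M$, if $p$ contains $t(\bar x)\in v$, then it contains $t(\bar x)=w$ for some $w\in M$.
\end{defn}

If $p$ is an end type, then the Skolem hull $H$ of $M$ together with a realization of $p$ satisfies $M\pe H$. The model $H$ need not be good, so we cut it down.

\begin{lemma}\label{cut}
Suppose that $M$ is good, $M\pe H$, and $\langle e_i\mid i<\omega\rangle$ is a strictly increasing sequence of correct ordinals of $H$ outside $M$. Then $M':=\bigcup_{i<\omega}H\restriction e_i$ is a good model of countable cofinality, with $M\pe M'\pe H$ and $M\ne M'$.
\end{lemma}
\begin{proof}
The $e_i$ are correct and cofinal in $M'$. Apply Lemma~\ref{good}(2).
\end{proof}

Models of countable cofinality can always be extended. This is the argument of Keisler and Morley \cite{KM68}, arranged so as to preserve goodness.

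\begin{lemma}\label{km}
Suppose that $M$ is good and of countable cofinality, and that $I$ is a linear order. Then there is a good $M'\ne M$ of countable cofinality such that $M\pe M'$, $|M'|\le|M|+|I|$, and $I$ embeds into the correct ordinals of $M'$.
\end{lemma}
\begin{proof}
Fix an increasing cofinal sequence $\langle c_j\mid j<\omega\rangle$ of ordinals of $M$. Let $\langle\varphi_j(\bar x,\bar u)\mid j<\omega\rangle$ list all formulas, each infinitely often. We find sets $H_j,s_j\in M$ such that:
\begin{enumerate}
\item $H_j$ is a correct set lying above $c_j$;
\item $\otp(H_j)$ is a correct ordinal greater than $c_j$;
\item for all $i\le j$ and all increasing tuples $\bar h$ from $H_j$ of the appropriate length, $\{\bar u\in V_{c_i}\mid\varphi_i(\bar h,\bar u)\}=s_i$.
\end{enumerate}

At step $j$, pick correct ordinals $\xi,\xi'$ with $c_j<\xi<\xi'$. There is a correct set $H$, of order-type greater than $\xi'$, that satisfies (3) for all $i<j$. For $j=0$ this is Lemma~\ref{good}(3). For $j>0$, apply the Moving Lemma to $H_{j-1}$, with $f:=\otp$ and $c:=c_{j-1}+\omega$.

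Color each increasing tuple $\bar h$ from $H$ by $\{\bar u\in V_{c_j}\mid\varphi_j(\bar h,\bar u)\}$. By the Erd\H{o}s--Rado theorem in $M$, there is a cardinal large enough that every such coloring on it has a homogeneous set of order-type $\xi$. As $\xi'$ is correct, the least such cardinal is below $\xi'$. So $H$ has a homogeneous subset $H_j$ of order-type $\xi$ lying above $c_j$. Let $s_j$ be its color.

Take variables $x_i$ for $i\in I+\omega$. For $i_1<\dots<i_l$, put $\varphi(x_{i_1},\dots,x_{i_l},\bar u)$ in $p$ iff, for all large $j$, it holds of all increasing $l$-tuples from $H_j$. By (3), $p$ is a complete type over $M$.

Suppose that $p$ contains $t(\bar x,\bar u)\in v$, where all parameters are displayed. Pick a large $j$ such that $\bar u,v\in V_{c_j}$ and $\varphi_j$ is the formula $t(\bar x,\bar u)=w$. For $\bar h$ from $H_j$, the value $w:=t(\bar h,\bar u)$ lies in $V_{c_j}$. By (3), $p$ contains $t(\bar x,\bar u)=w$. Thus $p$ is an end type.

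By (1), the $x_i$ are realized by new correct ordinals. Apply Lemma~\ref{cut} to those with $i\in\omega$.
\end{proof}

\subsection{Stages of uncountable cofinality}
Suppose that we have built a continuous $\pe$-chain up to a stage $\alpha$ of uncountable cofinality. To obtain an end type over its union, we climb a club in $\alpha$. At each step we move an object $a$ upward by the Moving Lemma, while freezing its type over a longer initial segment. At an accumulation point $\beta$, the type frozen so far must be realized in a later model of the chain. As in \cite[\S2.6]{BR21}, this will follow from three requirements: the ladders cohere, the rule for climbing is local, and the type obtained at $\beta$ is always realized.

One difficulty has no counterpart for trees. The realization of the limit type has to be movable again. For this it needs a new correct ordinal below it, by Lemma~\ref{moving}, and correct ordinals above it, by Lemma~\ref{good}. These must be parts of the object $a$ itself, and they are used up in the process. Our solution is to let $a$ be a long sequence of correct ordinals, and to trim it \emph{at both ends} at every accumulation point.

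This works only when the order-type of the ladder is bounded in advance. For ladders without such a bound, we shall use the Mahloness of the theory to turn the desired end type into a new predicate, and then climb shorter ladders in the expanded language.

\section{Stacks of ladder systems}

\begin{defn}\label{stack}
An \emph{$n$-stack} on $\kappa$ consists of a club $E\s\kappa$ and, for every $\alpha\in\acc(E)$, an integer $r(\alpha)\le n+1$ and clubs $C^k_\alpha$ in $\alpha$ for $r(\alpha)\le k\le n+1$, such that:
\begin{enumerate}
\item $C^{n+1}_\alpha=E\cap\alpha$, and $C^k_\alpha\s\acc(C^{k+1}_\alpha)$ for $r(\alpha)\le k\le n$;
\item if $\beta\in\acc(C^k_\alpha)$, then $r(\beta)\le k$ and $C^k_\beta=C^k_\alpha\cap\beta$;
\item if $r(\alpha)=0$, then $\otp(C^0_\alpha)\le\min(C^0_\alpha)$;
\item if $r(\alpha)>0$ and $\cf(\alpha)>\omega$, then $\alpha\notin\acc(C^{r(\alpha)}_{\alpha'})$ for any $\alpha'$.
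\end{enumerate}
\end{defn}

Note that Clause (4) implies that $r(\alpha)\le n$ whenever $\cf(\alpha)>\omega$. We shall derive stacks from Jensen's global square.

\begin{fact}[{Jensen \cite[\S5]{Jen72}; see also \cite[\S VI.6]{Dev84}, \cite{Zem10}}]\label{global}
Assume $V=L$. There is a sequence $\langle D_\alpha\mid\alpha\text{ a singular limit ordinal}\rangle$ such that:
\begin{enumerate}
\item $D_\alpha$ is a club in $\alpha$ of order-type less than $\alpha$;
\item if $\beta\in\acc(D_\alpha)$, then $\beta$ is singular and $D_\beta=D_\alpha\cap\beta$;
\item if $\alpha$ is a singular cardinal of uncountable cofinality, then every sufficiently large cardinal $\beta\in\acc(D_\alpha)$ has the following property. Whenever $\gamma>\beta$ and $L_\gamma\models\zfc^-+{}$``$\beta$ is regular'', there is an elementary embedding $\pi$ of $L_\gamma$ into some $L_{\gamma'}$ with $\pi(\beta)=\alpha$.
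\end{enumerate}
\end{fact}

\begin{remark}
Clauses (1) and (2) are the usual statement of global square, and they suffice for the case $n=0$. Clause (3) is read off from the fine-structural construction of the sequence. That construction maps the least level of the $J$-hierarchy over which $\beta$ is definably singular into the corresponding level for $\alpha$. The map preserves $\Sigma_0$ formulas and, for large enough $\beta$, sends $\beta$ to $\alpha$ whenever $\beta$ is in its domain. Any $L_\gamma$ as in Clause (3) is an element of that domain, and $\pi$ is the restriction of the map to $L_\gamma$.
\end{remark}

\begin{lemma}\label{short}
Given a sequence satisfying Clauses (1) and (2) of Fact~\ref{global}, there are nonempty final segments $S^0_\alpha$ of the $D_\alpha$ such that $\otp(S^0_\alpha)\le\min(S^0_\alpha)$, and $S^0_\beta=S^0_\alpha\cap\beta$ for all $\beta\in\acc(S^0_\alpha)$.
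\end{lemma}
\begin{proof}
Let $\epsilon:=\otp(D_\alpha)$. Set $\mu_0:=0$, and $\mu_{i+1}:=D_\alpha(\mu_i+1)$ as long as $\mu_i<\epsilon$. If this went on forever, then $\mu:=\sup_i\mu_i$ would be an element of $\acc(D_\alpha)\cup\{\alpha\}$ with $\otp(D_\mu)=\mu$, which is impossible. So there is an $i$ with $\mu_i<\epsilon\le\mu_{i+1}$. Let $S^0_\alpha:=D_\alpha\setminus\mu_{i+1}$.

If $\beta\in\acc(S^0_\alpha)$, then $\mu_i+1<\otp(D_\beta)<\epsilon$. Hence the computation for $\beta$ ends with the same $\mu_{i+1}$.
\end{proof}

The next proof follows Jensen's treatment of cardinals that are not weakly compact \cite[\S6]{Jen72}. In it, limit cardinals are understood to be uncountable.

\begin{lemma}\label{long}
Assume $V=L$ and let $0<k<\omega$. To every limit cardinal $\alpha$ that is not $k$-Mahlo one can assign a closed subset $S^k_\alpha$ of $\alpha$ such that:
\begin{enumerate}
\item if $\cf(\alpha)>\omega$, then $S^k_\alpha$ is cofinal in $\alpha$;
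\item if $\beta\in\acc(S^k_\alpha)$ is a limit cardinal, then $\beta$ is not $(k-1)$-Mahlo, and $S^k_\beta=S^k_\alpha\cap\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $\gamma>\alpha$ a \emph{witness} for a limit cardinal $\alpha$ iff $L_\gamma$ satisfies $\zfc^-$, believes that $\alpha$ is regular, and contains a club in $\alpha$ with no $(k-1)$-Mahlo elements. Note that $L_\gamma$ is right about cardinals and Mahloness below $\alpha$. Let $\Gamma$ be the class of limit cardinals that have a witness. It contains every inaccessible that is not $k$-Mahlo.

$\br$ Suppose that $\alpha\in\Gamma$, and let $\gamma$ be its least witness. For $\beta<\alpha$, let $X_\beta$ be the Skolem hull of $\beta\cup\{\alpha\}$ in $L_\gamma$. Put
$$S^k_\alpha:=\{\beta<\alpha\mid X_\beta\cap\alpha=\beta\}.$$
For each Skolem function of $L_\gamma$, the relevant closure points form a club in $\alpha$, because $\alpha$ is regular in $L_\gamma$. So $S^k_\alpha$ is the intersection of countably many clubs, and (1) follows.

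Let $\beta\in S^k_\alpha$. Then $\beta$ is a limit cardinal. Some club in $\alpha$ without $(k-1)$-Mahlo elements belongs to $X_\beta$, and $\beta$ lies on that club. By condensation, $X_\beta$ collapses to some $L_{\bar\gamma}$, with $\alpha$ going to $\beta$. By elementarity, $\bar\gamma$ is the least witness for $\beta$. The collapse preserves the hulls $X_\xi$ for $\xi<\beta$, so $S^k_\beta=S^k_\alpha\cap\beta$.

$\br$ Suppose that $\alpha\notin\Gamma$, so that $\alpha$ is singular. Put $\eta:=\sup(\acc(D_\alpha)\cap\Gamma)$ and $S^k_\alpha:=D_\alpha\setminus\eta$. An embedding as in Fact~\ref{global}(3) turns a witness for $\beta$ into a witness for $\alpha$. Hence $\eta<\alpha$ whenever $\cf(\alpha)>\omega$. If $\beta\in\acc(S^k_\alpha)$ is a limit cardinal, then $\beta$ is singular, is not in $\Gamma$, and gives rise to the same $\eta$. This proves (2).
\end{proof}

\begin{thm}\label{stacksexist}
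Let $\kappa$ be an inaccessible that is not $(n+1)$-Mahlo. Assume either that $V=L$, or that $n=0$ and $0^\sharp$ does not exist. Then $\kappa$ carries an $n$-stack.
\end{thm}
\begin{proof}
Let $E\s\kappa$ be a club of uncountable strong limit cardinals, none of them $n$-Mahlo. Every $\alpha\in E$ that is not inaccessible is singular in $L$; in the second case this follows from the covering lemma \cite[Chapter~V]{Dev84}. So Lemma~\ref{short}, applied in $L$, provides $S^0_\alpha$ for such $\alpha$. For $0<k\le n$, take $S^k_\alpha$ from Lemma~\ref{long}.

Let $\alpha\in\acc(E)$ and $C^{n+1}_\alpha:=E\cap\alpha$. Suppose that $C^{k+1}_\alpha$ has been defined. If $\alpha$ is not $k$-Mahlo and $\acc(C^{k+1}_\alpha)\cap S^k_\alpha$ is cofinal in $\alpha$, then let $C^k_\alpha$ be this set. Otherwise stop, and let $r(\alpha):=k+1$. If we reach $C^0_\alpha$, let $r(\alpha):=0$.

Clauses (1) and (3) of Definition~\ref{stack} are immediate. Clause (2) follows by downward induction on $k$ from the coherence of the sets $S^k_\alpha$. For Clause (4), suppose that $\cf(\alpha)>\omega$ and $r(\alpha)=k+1$. We can only have stopped because $\alpha$ is $k$-Mahlo. So $k<n$, and by Lemma~\ref{long}(2), $\alpha$ is not an accumulation point of any $C^{k+1}_{\alpha'}$.
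\end{proof}

\section{Two kinds of conditions}

We now describe the objects that will climb the ladders. Throughout this section, $M$ is a good $\cL$-model. The property of being a condition and the relation of extension will be absolute between good models $M\pe M'$.

\subsection{Short conditions}
A \emph{reserve of length $\gamma$} in $M$ consists of a strictly increasing sequence $\langle\nu_\epsilon\mid\epsilon\le\gamma\rangle$ and a strictly decreasing sequence $\langle m_\epsilon\mid\epsilon\le\gamma\rangle$ of ordinals of $M$, with $\nu_\gamma+\omega\le m_\gamma$, and $m_{\epsilon'}+\omega\le m_\epsilon$ for $\epsilon<\epsilon'$. These sequences are external to $M$. Given a reserve, define intervals in $M$ by
$$I_\epsilon:=(\nu_\epsilon,m_\epsilon),\qquad J_\epsilon:=[\nu_\epsilon,m_\epsilon+\omega).$$
Then $I_{\epsilon'}\s J_{\epsilon'}\s I_\epsilon$ whenever $\epsilon<\epsilon'\le\gamma$.

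\begin{defn}
A \emph{short condition of index $\epsilon$} is a pair $(c,Y)\in M$ such that $Y$ is a strictly increasing function from $I_\epsilon$ onto a correct set, and $m_0<c<\min(\im(Y))$. Its \emph{height} is $c$.

A short condition $(c',Y')$ of index $\epsilon'>\epsilon$ \emph{extends} $(c,Y)$ iff $c\le c'$ and $Y'\equiv_cY\restriction I_{\epsilon'}$.
\end{defn}

Extension is transitive, because the endpoints of all the intervals lie below $c$. Short conditions of index $0$ and of arbitrarily large height exist, by Lemma~\ref{good}(3).

\begin{lemma}\label{shortstep}
Every short condition of index $\epsilon<\gamma$ has extensions of index $\epsilon+1$ and of arbitrarily large height.
\end{lemma}
\begin{proof}
Given $(c,Y)$ and $d\ge c$, the Moving Lemma yields $Y'\equiv_cY\restriction I_{\epsilon+1}$ with $\min(\im(Y'))>d$. Then $(d,Y')$ is such an extension.
\end{proof}

\begin{lemma}\label{shortlimit}
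Let $\ell\le\gamma$ be a nonzero limit ordinal. For $\epsilon<\ell$, let $(c_\epsilon,Y_\epsilon)$ be a short condition of index $\epsilon$ extending all the earlier ones, and suppose that the $c_\epsilon$ are cofinal in $M$.

Then there is a good $M'$ of countable cofinality, with $M\pe M'$ and $|M'|=|M|$, containing a short condition of index $\ell$ that extends all the $(c_\epsilon,Y_\epsilon)$ and whose height is outside $M$.
\end{lemma}
\begin{proof}
Let $p_\epsilon$ be the type of $Y_\epsilon\restriction J_\ell$ over $M\restriction c_\epsilon$. These types increase with $\epsilon$, so their union $p$ is a complete type over $M$.

Suppose that $p$ contains $t(x)\in v$. Take $\epsilon$ so large that $v$ and the parameters of $t$ lie in $M\restriction c_\epsilon$. Then $w:=t(Y_\epsilon\restriction J_\ell)$ lies there too, so $p$ contains $t(x)=w$. Thus $p$ is an end type.

Let $H$ be the Skolem hull of $M$ and a realization $Y$ of $p$. Then $Y$ is a strictly increasing function from $J_\ell$ onto a correct set lying above all the ordinals of $M$. Let $M'$ be given by Lemma~\ref{cut} for $e_i:=Y(m_\ell+i)$. The pair $(Y(\nu_\ell),Y\restriction I_\ell)$ belongs to $M'$ and is the required condition.
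\end{proof}

\subsection{Long conditions}
Let $0<k<\omega$, and expand $\cL$ to $\cL'$ by a new unary predicate.

\begin{defn}
A \emph{long condition of rank $k$} is a triple $q=(c,\delta,B)\in M$ such that:
\begin{itemize}
\item $\delta$ is correct in $M$, and $M\models B\s V_\delta$;
\item the structure $\m_q:=(M\restriction\delta,B)$ satisfies $\zfc_{k-1}(\cL')$;
\item $c<\delta$, and $c$ is correct in $\m_q$.
\end{itemize}
Its \emph{height} is $c$, and its \emph{stem} is $\m_q\restriction c$. We say that $q'$ \emph{extends} $q$ iff the stem of $q'$ is an elementary end extension of the stem of $q$.
\end{defn}

By Lemma~\ref{good}(1), both $\m_q$ and the stem of $q$ are good.

\begin{lemma}\label{longstep}
Every long condition has extensions of the same rank and of arbitrarily large height.
\end{lemma}
\begin{proof}
Given $q=(c,\delta,B)$ and $d\ge c$, the Moving Lemma yields $(\delta',B')\equiv_c(\delta,B)$ with $\delta'>d$. Then $\delta'$ is correct, and $\m':=(M\restriction\delta',B')$ satisfies the same formulas with parameters in $M\restriction c$ as $\m_q$ does. Hence $\m_q\restriction c\pe\m'$. As $\m'$ is good, it has a correct ordinal $c'>d$. Take $(c',\delta',B')$.
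\end{proof}

Call a long condition $q$ \emph{fertile} iff for every good $(M',B')$ elementarily equivalent to $\m_q$, the $\cL$-model $M'$ has a good proper elementary end extension of countable cofinality and of cardinality $|M'|$. Extensions of fertile conditions are fertile. The next lemma is the only place where the Mahlo scheme is used.

\begin{lemma}\label{fertile}
If $M\models\zfc_k(\cL)$, then $M$ contains a fertile long condition of rank $k$.
\end{lemma}
\begin{proof}
By the Mahlo scheme and recursive saturation, there is a correct $\delta$ that is $(k-1)$-Mahlo in $M$. Let $a\in M$ be a strictly increasing function from $\omega^M$ onto a correct set lying above $\delta$. Let $\delta^*$ be correct with $a\in V_{\delta^*}$. Working in $M$, put
$$B:=\{\langle\varphi,u\rangle\mid\varphi(x,y)\text{ is an $\cL$-formula},\ u\in V_\delta,\ V_{\delta^*}\models\varphi(a,u)\}.$$
As $\delta$ is $(k-1)$-Mahlo, $\m:=(M\restriction\delta,B)$ satisfies $\zfc_{k-1}(\cL')$. So $(c,\delta,B)$ is a long condition of rank $k$ for any $c$ correct in $\m$.

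On standard formulas, $B$ codes the type of $a$ over $M\restriction\delta$. This type has the following features:
\begin{itemize}
\item it is complete;
\item it is finitely satisfiable in $M\restriction\delta$, since $\delta$ is correct;
\item it is an end type, since $V_\delta$ is transitive;
\item it says that $x$ is a strictly increasing $\omega$-sequence with correct range, lying above each ordinal of $M\restriction\delta$.
\end{itemize}
Each of these four assertions is a scheme of $\cL'$-sentences true in $\m$. So whenever $(M',B')\equiv\m$, the predicate $B'$ codes a type over $M'$ with the same features. If $M'$ is good, let $a'$ realize this type, and apply Lemma~\ref{cut} to the Skolem hull of $M'\cup\{a'\}$ with $e_i:=a'(i)$.
\end{proof}

\section{The construction}

\begin{thm}\label{main}
Suppose that $\kappa$ carries an $n$-stack. Then every consistent $\cL$-theory $T\supseteq\zfc_n(\cL)$ has a $\kappa$-like model.
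\end{thm}
\begin{proof}
Fix an $n$-stack as in Definition~\ref{stack}. We build a strictly increasing and continuous $\pe$-chain $\langle N_\alpha\mid\alpha\in E\rangle$ of good models of $T$, each of size less than $\kappa$. Its union will be a $\kappa$-like model of $T$. Below, ``least'' refers to a fixed well-ordering of all the objects involved.

Let $N_{\min(E)}$ be a countable good model of $T$. At each $\alpha\in E$ we produce a good model $N^*_\alpha$ of countable cofinality, with $N_\alpha\pe N^*_\alpha$ and $|N^*_\alpha|=|N_\alpha|$. We then obtain the next model of the chain by applying Lemma~\ref{km} to $N^*_\alpha$, with $I$ the sum of $\alpha+1$ and its reverse. That model has countable cofinality and contains a reserve of length $\alpha$. We fix one and call it the \emph{$\alpha$-reserve}. For $\alpha\notin\acc(E)$ we simply take $N^*_\alpha:=N_\alpha$. So all the work takes place at $\alpha\in\acc(E)$, where $N_\alpha$ is the union of the earlier models.

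Put $\cL_{n+1}:=\cL$, and for $1\le k\le n$ let $\cL_k:=\cL_{k+1}\cup\{B_k\}$, with $B_k$ a new unary predicate. For $1\le k\le n$, a \emph{level-$k$ condition} is a long condition of rank $k$ in a good $\cL_{k+1}$-model, the new predicate being $B_k$. A \emph{level-$0$ condition} for $\alpha$ is a short condition in a good $\cL_1$-model, with respect to the $\min(C^0_\alpha)$-reserve.

At each $\alpha\in\acc(E)$ we shall define models $M^k_\alpha$, a \emph{canonical sequence} of level-$k$ conditions for each $k$ with $r(\alpha)\le k\le n$, and, for certain $k$, good models $P^k_\alpha$ and conditions $\sigma^k_\alpha$. We maintain the following:
\begin{enumerate}
\item[(a)] For $\max\{1,r(\alpha)\}\le k\le n+1$, $M^k_\alpha$ is a good model of $\zfc_{k-1}(\cL_k)$. Moreover, $M^{n+1}_\alpha=N_\alpha$, and $M^k_\alpha$ is an expansion of $M^{k+1}_\alpha$ if $k\le n$.
\item[(b)] If $k\ge1$ and $\beta\in\acc(C^k_\alpha)$, then $M^k_\beta\pe P^k_\beta\pe M^k_\alpha$.
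\item[(c)] If $k\le n$ and $\alpha\in\acc(C^k_{\alpha'})$ for some $\alpha'$, then $\sigma^k_\alpha$ is a level-$k$ condition in $P^{k+1}_\alpha$. Its height is outside $N_\alpha$, and it extends every term of the canonical sequence of level $k$ at $\alpha$. If $k\ge1$, its stem is $P^k_\alpha$. If $k=0$, its index is $\otp(C^0_\alpha)$.
\end{enumerate}
We shall also have $N_\alpha\pe P^{n+1}_\alpha\pe N^*_\alpha$, which gives (b) for $k=n+1$.

\medskip
\emph{Climbing the ladders.} Let $\alpha\in\acc(E)$, and put $M^{n+1}_\alpha:=N_\alpha$. We treat $k=n,n-1,\dots,r(\alpha)$ in turn. Suppose that $M^{k+1}_\alpha$ has been defined and that (a) and (b) hold at level $k+1$. For $\epsilon<\ell:=\otp(C^k_\alpha)$, write
$$\beta_\epsilon:=C^k_\alpha(\epsilon),\qquad K_\epsilon:=M^{k+1}_{\beta_\epsilon}.$$
Since $C^k_\alpha\s\acc(C^{k+1}_\alpha)$, coherence and (b) show that $\langle K_\epsilon\mid\epsilon<\ell\rangle$ is a strictly increasing $\pe$-chain with union $M^{k+1}_\alpha$.

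The canonical sequence $\langle q_\epsilon\mid\epsilon<\ell\rangle$ is defined by recursion. Each $q_\epsilon$ will be a level-$k$ condition in $K_{\epsilon+1}$ that extends all the earlier ones and has height outside $K_\epsilon$. If $k=0$, it will have index $\epsilon$. This makes sense, because $\ell\le\beta_0$ and the $\beta_0$-reserve lies in $K_1$.

$\br$ Let $q_0$ be the least condition with these properties, which we also require to be fertile if $k\ge1$. For $k\ge1$ it exists by Lemmas \ref{fertile} and~\ref{longstep}, since $K_1\models\zfc_k(\cL_{k+1})$. For $k=0$ it exists by Lemma~\ref{good}(3).

$\br$ Let $q_{\epsilon+1}$ be the least condition with these properties. It exists by Lemma~\ref{shortstep} or Lemma~\ref{longstep}.

$\br$ For a nonzero limit $\epsilon<\ell$, let $q_\epsilon:=\sigma^k_{\beta_\epsilon}$.

None of the three rules mentions $\alpha$. Thus:

\begin{dependencies}\label{dep}
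Given the objects built at earlier stages, $q_\epsilon$ is determined by $k$ and $\langle\beta_{\epsilon'}\mid\epsilon'\le\epsilon+1\rangle$.
\end{dependencies}

\begin{claim}
For a nonzero limit $\epsilon<\ell$, $q_\epsilon$ has the promised properties.
\end{claim}
\begin{proof}
Write $\beta:=\beta_\epsilon$. Then $C^k_\beta=C^k_\alpha\cap\beta$. By Dependencies~\ref{dep}, the canonical sequence of level $k$ at $\beta$ is $\langle q_{\epsilon'}\mid\epsilon'<\epsilon\rangle$. By (c), $\sigma^k_\beta$ is a condition in $P^{k+1}_\beta$ that extends all of its terms, has height outside $K_\epsilon$, and has index $\epsilon$ if $k=0$. Finally, $\beta\in\acc(C^{k+1}_{\beta_{\epsilon+1}})$, so (b) gives $P^{k+1}_\beta\pe K_{\epsilon+1}$.
\end{proof}

The heights of the $q_\epsilon$ are cofinal in $N_\alpha$. If $k\ge1$, let $M^k_\alpha$ be the union of their stems. It is the union of a $\pe$-chain of good models of $\zfc_{k-1}(\cL_k)$, and its reduct to $\cL_{k+1}$ is $M^{k+1}_\alpha$. So (a) holds. If $\beta=\beta_\epsilon\in\acc(C^k_\alpha)$, then $M^k_\beta$ is the union of the stems of the $q_{\epsilon'}$ for $\epsilon'<\epsilon$, and $P^k_\beta$ is the stem of $q_\epsilon$. So (b) holds as well.

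\medskip
\emph{Extending the model.} Write $r:=r(\alpha)$. We define an integer $s$ with $\max\{1,r\}\le s\le n+1$, and a good proper elementary end extension $M^*_\alpha$ of $M^s_\alpha$, of countable cofinality and of size $|N_\alpha|$.

$\br$ If $r=0$, let $s:=1$, and apply Lemma~\ref{shortlimit} to $M^1_\alpha$ and the canonical sequence of level $0$. Let $\sigma^0_\alpha\in M^*_\alpha$ be the short condition that it provides.

$\br$ If $r>0$ and $\cf(\alpha)=\omega$, let $s:=r$. The model $M^r_\alpha$ has countable cofinality, so Lemma~\ref{km} applies to it.

$\br$ If $r>0$ and $\cf(\alpha)>\omega$, then $r\le n$, and we let $s:=r+1$. The model $M^r_\alpha$ is good and elementarily equivalent to $\m_{q_0}$, where $q_0$ is the first term of the canonical sequence of level $r$. As $q_0$ is fertile, $M^{r+1}_\alpha$ has the required extension.

Let $N^*_\alpha$ be the reduct of $M^*_\alpha$ to $\cL$. Choose correct ordinals of $M^*_\alpha$
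$$c^s<\delta^s<c^{s+1}<\dots<c^n<\delta^n<c^{n+1},$$
all outside $N_\alpha$. If $r=0$, choose them so that $\sigma^0_\alpha\in M^*_\alpha\restriction c^1$. For $s\le k\le n+1$, let $P^k_\alpha$ be the reduct of $M^*_\alpha\restriction c^k$ to $\cL_k$. It is good, and $M^k_\alpha\pe P^k_\alpha$. For $s\le k\le n$, let
$$\sigma^k_\alpha:=(c^k,\delta^k,B_k\cap V_{\delta^k}),$$
as computed in $M^*_\alpha$.

\begin{claim}
Clause (c) holds at $\alpha$.
\end{claim}
\begin{proof}
Suppose that $k\le n$ and $\alpha\in\acc(C^k_{\alpha'})$. Then $k\ge r$. In the third case above we even have $k>r$, by Definition~\ref{stack}(4). So either $k=r=0$ or $k\ge s$.

If $k=0$, then $\sigma^0_\alpha$ belongs to $P^1_\alpha$, and Lemma~\ref{shortlimit} gives the rest.

If $k\ge s$, then $\sigma^k_\alpha$ belongs to $P^{k+1}_\alpha$, and $\delta^k$ is correct there. The structure $\m_{\sigma^k_\alpha}$ is elementarily equivalent to $M^k_\alpha$, and $c^k$ is correct in it. So $\sigma^k_\alpha$ is a long condition of rank $k$ with stem $P^k_\alpha$. Since $M^k_\alpha\pe P^k_\alpha$, it extends every term of the canonical sequence.
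\end{proof}

This completes the recursion. As $\kappa$ is regular, every $N_\alpha$ has size less than $\kappa$, and the theorem follows.
\end{proof}

\section{Transfer and completeness}\label{transfer}

Let $\cL:=\{{\in},{\lhd},A\}$, with $A$ unary. Fix a countable vocabulary, which we may take to be relational, with symbols $R_1,R_2,\dots$. Regard $A$ as coding a structure for it: the universe is $U:=\{x\mid A(\langle0,x\rangle)\}$, and $R_i(\bar x)$ stands for $A(\langle i,\bar x\rangle)$.

Translate each sentence $\psi$ of the logic with $Q$ into an $\cL$-sentence $\psi^*$, by relativizing it to $U$ and reading $Qx\,\varphi$ as ``the $x\in U$ that satisfy $\varphi$ form a proper class''. For a set of sentences $\Sigma$, let $\Sigma^*$ consist of their translations together with the sentence $\exists x\,(x\in U)$.

\begin{lemma}\label{translate}
Let $\Sigma$ be a countable set of sentences of the logic with $Q$.
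\begin{enumerate}
\item If $\lambda$ is $n$-Mahlo and $\Sigma$ has a $\lambda$-model, then $\Sigma^*\cup\zfc_n(\cL)$ is consistent.
\item If $\kappa$ carries an $n$-stack and $\Sigma^*\cup\zfc_n(\cL)$ is consistent, then $\Sigma$ has a $\kappa$-model.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the L\"owenheim--Skolem argument, $\Sigma$ has a $\lambda$-model of size at most $\lambda$. Code it by a set $A\s V_\lambda$, and let $\lhd$ well-order $V_\lambda$. A subset of $V_\lambda$ fails to be an element of $V_\lambda$ iff it has size $\lambda$. So $(V_\lambda,{\in},{\lhd},A)$ satisfies $\Sigma^*\cup\zfc_n(\cL)$.

(2) By Theorem~\ref{main}, the theory has a $\kappa$-like model $N$. As $\kappa$ is regular, a definable class of $N$ has size less than $\kappa$ iff it is included in some $N\restriction c$, that is, iff it is a set of $N$. So the structure coded by $A$ in $N$ is a $\kappa$-model of $\Sigma$.
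\end{proof}

\begin{proof}[Proof of Theorem A]
A linear order is $\kappa$-like iff, as a $\kappa$-model, it satisfies
$$Qx\,(x=x)\wedge\forall y\,\neg Qx\,(x<y).$$
The same holds for $\lambda$. Add this sentence and the axioms of linear order to the given first-order theory, and apply Lemma~\ref{translate} together with Theorem~\ref{stacksexist}.
\end{proof}

\begin{cor}[Completeness]\label{completeness}
Suppose that $\kappa$ is $n$-Mahlo but not $(n+1)$-Mahlo. Assume either that $V=L$, or that $n=0$ and $0^\sharp$ does not exist. Then a countable set of sentences $\Sigma$ has a $\kappa$-model iff $\Sigma^*\cup\zfc_n(\cL)$ is consistent.

In particular, $\val_\kappa$ is recursively enumerable and depends only on $n$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{stacksexist} and Lemma~\ref{translate} with $\lambda:=\kappa$. It follows that $\psi\in\val_\kappa$ iff the recursive theory $\{\neg\psi\}^*\cup\zfc_n(\cL)$ is inconsistent.
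\end{proof}

\begin{proof}[Proof of Theorem B]
In $L$, every limit cardinal is a strong limit. So Clauses (1)--(3) of Fact~\ref{classical} cover the successor cardinals, the singular cardinals, and the cardinals that are $n$-Mahlo for all $n$. Corollary~\ref{completeness} covers the remaining ones.
\end{proof}

\begin{cor}\label{zfcmodels}
Suppose that $0^\sharp$ does not exist and that $\kappa$ is an inaccessible that is not Mahlo. Then every consistent extension of $\zfc$ in the language of set theory has a $\kappa$-like model.
\end{cor}
\begin{proof}
Global choice is conservative over $\zfc$ \cite{Fel71}, so the given theory is consistent with $\zfc_0(\{{\in},{\lhd}\})$. Apply Theorems \ref{stacksexist} and~\ref{main}.
\end{proof}

\section{Some open problems}

By Theorem~A, a failure of transfer at the first inaccessible would imply that $0^\sharp$ exists. We do not know whether such a failure is possible.

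\begin{q}
Is it consistent, relative to large cardinals, that $\lambda\not\to\kappa$ for two inaccessibles $\kappa$ and $\lambda$, with $\kappa$ not Mahlo?
\end{q}

Our ladders were used only to pass through limit stages. Those of \cite{BR21} also carry predictions at their non-accumulation points, and this is how large antichains are ruled out. Adding such predictions to our stacks may allow one to control homogeneous sets in the resulting models.

\begin{q}
Assume $V=L$, and let $\kappa$ be the first inaccessible. Is the logic of Magidor and Malitz \cite{MM77} recursively axiomatizable and countably compact in the $\kappa$-interpretation?
\end{q}

\end{document}
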